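\documentclass[12pt]{article}
\title{The area of the self-avoiding loop}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Disk}{\mathbb{D}}
\newcommand{\Prob}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\F}{{\cal F}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{{\rm dist}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\Ai}{{\rm Ai}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\def\Pf{\noindent{\bf Proof.} }
\def\endpf{\hfill$\square$\medskip}

\begin{document}
\maketitle

\begin{abstract}
We show that the outer boundary of a Brownian loop, conditioned on its $4/3$-dimensional length, encloses an area that is distributed like a constant times the area under a Brownian excursion. This is the continuum form of the conjecture of Richard, Guttmann and Jensen on self-avoiding polygons. The proof compares a loop that is about to touch itself with two loops that are about to touch each other.
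\end{abstract}

\section{Introduction}

The Brownian loop measure of Lawler and Werner \cite{LW} grew out of the study of conformal restriction \cite{LSWrest}, and one aim of that study was to understand long self-avoiding walks in the plane. Taking outer boundaries turns the loop measure into a measure $\mu$ on simple loops. Werner \cite{W2} proved that, up to a constant factor, no other measure on simple loops satisfies conformal restriction. These loops look locally like SLE$_{8/3}$, and $\mu$ is the conjectured scaling limit of critical self-avoiding polygons \cite{LSWsaw}.

The first two things that one measures on a polygon are its perimeter and its area. Neither is conformally invariant, and SLE methods have said little about their joint law. There is nevertheless a precise prediction. In 2001, Richard, Guttmann and Jensen \cite{RGJ} conjectured that the perimeter-area generating function of rooted polygons has a scaling limit given by the logarithmic derivative of the Airy function. In probabilistic terms, the area of a uniform polygon with $N$ steps, divided by $N^{3/2}$, should converge to a multiple of the area $\bf e$ under a Brownian excursion of duration one. The law of $\bf e$ is known as the Airy distribution. Cardy \cite{C2} gave a field-theoretic argument for the conjecture, and Richard \cite{R1} proposed and tested the same law for outer boundaries of random walk loops. We will prove that the prediction holds for $\mu$.

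\medbreak

The role of the perimeter is played by the Minkowski content
\[ L(\omega)=\lim_{\delta\to0}\delta^{-2/3}\,{\rm area}\{z:\dist(z,\omega)\le\delta\}, \]
which exists for almost every loop \cite{LR,Zloop}. We call it the length, and we write $A(\omega)$ for the enclosed area. Let $\bar\mu$ be the measure $\mu$ per unit area, that is, modulo translations. Let $n$ be the image of $L\,\bar\mu$ under $(L,A)$; the factor $L$ accounts for the choice of a root. By scaling, $A/L^{3/2}$ is independent of $L$ under $n$, and there is a constant $b$ such that $\int(1-e^{-sL})\,dn=\sqrt{bs}$.

\begin{theorem}\label{main}
Given the length $L$ of the loop, its area has the law of $\frac35\sqrt{2/b}\;L^{3/2}\,{\bf e}$. Equivalently, for all $s,g>0$,
\[ \int(1-e^{-sL-gA})\,dn=-\Big(\frac{3bg}5\Big)^{1/3}\;\frac{\Ai'}{\Ai}\Big(\frac{b^{1/3}\,s}{(3g/5)^{2/3}}\Big). \]
\end{theorem}

This can be phrased without infinite measures.

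\begin{corollary}\label{bridge}
Let $L$ and $A$ be the length and the enclosed area of the outer boundary of a planar Brownian bridge of duration one. Under the law of the bridge weighted by $L^{3/2}$, the ratio $A/L^{3/2}$ is distributed like a multiple of $\bf e$. In particular, $\E[L^{3/2}]\;\E[A^2L^{-3/2}]=2\pi/15$.
\end{corollary}

The closest earlier result is the formula $\E[A]=\pi/5$ of Garban and Trujillo Ferreras \cite{GT}, which we use to identify the constant $3/5$. The Airy law was known for exactly solvable families such as staircase polygons (see \cite{R2}). For $\mu$, even the ratio of the variance to the squared mean at fixed length does not seem to have been established. We do not prove that lattice polygons converge to $\mu$, so the lattice conjecture itself is not settled here.

\medbreak

Here is the idea, in informal terms. Choose two points $z_1,z_2$ on the loop according to length. Slide one of the two arcs between them rigidly, by $\eps/|z_1-z_2|$, in the direction perpendicular to the chord. The length does not change, and the area changes by $\eps$. The obstruction is that the two arcs may collide, and at a collision the loop is pinched into two loops. It turns out that the flux of measure through pinched loops is proportional to the flux through pairs of independent loops that touch, provided that the direction of motion is turned by a right angle. The turned vector field is $(z_2-z_1)/|z_2-z_1|^2$. Its flux is $2\pi$, whatever the shapes of the two loops are. Self-avoidance therefore disappears from the computation, and one is left with the closed equation
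\begin{equation}\label{closed}
\int L\,\p_Af\,dn=c_1\,Q(f),\quad Q(f):=\iint[f(x+y)-f(x)-f(y)]\,n(dx)\,n(dy).
\end{equation}
Its Laplace transform is the Riccati equation of the Airy function. Much of the work comes from the fact that the neighborhoods of $z_1$ and $z_2$ give infinite contributions. We have to show that these leave no finite remainder.

Some ingredients have precedents. Infinitesimal restriction was related to the stress tensor in \cite{FW,DRC}, and the invariance of $\mu$ under single-valued holomorphic vector fields is exploited in \cite{CP,BJ}. Our vector fields are multivalued, and this produces a quadratic term, as in the loop equations of gauge theory \cite{MM}. The removal of an interaction by a flux computation recalls the work of Brydges and Imbrie on branched polymers \cite{BI}.

The next section fixes notation and recalls the results that we use, and Section 3 contains estimates. The identity relating one loop to two loops is proved in Section 4. In Section 5 we derive (\ref{closed}) from it and solve that equation.

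\section{Notations}

We write $\Disk$ for the unit disk, $B(z,r)$ for an open disk, $\hat\C$ for the sphere, $d^2z$ for area, and $\p,\bar\p$ for the complex derivatives. The constants $c,C$ are positive and may change from line to line.

In each argument there is a small parameter $\delta$ (called $\eps$ in \S\ref{s.loop}). We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le C_\alpha\delta^{-\alpha}Y$ for every $\alpha>0$. A set is {\em negligible} if its measure is $O(\delta^N)$ for every $N$. We say that $X\prec Y$ outside a negligible set if $\{|X|>\delta^{-\alpha}Y\}$ is negligible for every $\alpha>0$.

For a simple loop $\omega$ and $a\notin\omega$, let $\Omega(a)$ be the component of $\hat\C\setminus\omega$ that contains $a$, and let $r(a)$ be its conformal radius at $a$. Put $\sigma(a)=1$ if $a$ is inside $\omega$, and $\sigma(a)=-1$ otherwise. One has $r(a)\ge\dist(a,\omega)$, and the two are comparable when $\dist(a,\omega)\le\diam\,\omega$.

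\medbreak

By SLE we always mean chordal SLE$_{8/3}$. Its law in a simply connected domain $D$, from $a$ to $b$, is denoted by $\Prob_D$. Let $Z_D(a,b)=H_D(a,b)^{5/8}$, where $H_D$ is the boundary Poisson kernel. When boundaries are rough we only use conformally invariant ratios of these functions. We need the following facts.
\begin{itemize}
\item SLE is reversible \cite{Zrev}. If $D'\subset D$ agrees with $D$ near $a$ and $b$, then $\Prob_D$ restricted to curves in $D'$ is $(Z_{D'}/Z_D)\,\Prob_{D'}$ \cite{LSWrest}.
\item The law of an initial segment $\gamma$ with tip $y$, multiplied by the factor $Z_D(a,b)/Z_{D\setminus\gamma}(y,b)$, does not depend on $b$ \cite{SW}.
\item If two disjoint curves have distinct endpoints, and each is an SLE in the complement of the other, then they are independent SLEs conditioned to be disjoint \cite{BPW}.
\item SLE is the right boundary of a Poisson collection of Brownian excursions from the left boundary arc \cite{W1}.
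\item For SLE in $\Disk$ with endpoints at angular distance $\theta$, the probability to meet $B(0,s)$ is $c\sin^2(\theta/2)\,s^{2/3}(1+O(s^{c'}))$ \cite{LR}. The multi-point estimate of \cite{RZ} implies that $s^{-2/3}\,{\rm area}\{|z|\le 3/4:\dist(z,\gamma)\le s\}$ has all its moments bounded, uniformly in $s$ and $\theta$.
\end{itemize}

The restrictions of $\mu$ to subdomains of $\hat\C$ are conformally invariant \cite{W2}. In particular, one can replace the outer boundary of the Brownian loop by the boundary seen from any given point. The following facts are proved in \cite[Section 4]{Zloop}.
\begin{itemize}
\item Almost every loop can be parametrized by its Minkowski content measure $\ell$, which is conformally covariant with exponent $4/3$.
\item One has $\mu(d\omega)\ell(dz)=\mu_z(d\omega)\,d^2z$. Under $\mu_z$, given an initial arc, the rest of the loop is an SLE. The quantities $\mu_0(\diam>R)=cR^{-2/3}$ and $\mu_0(L>1)$ are finite.
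\item The measure $\mu_0(d\omega)\ell(dz)$ is $c|z|^{-4/3}d^2z$ times the law of two-sided whole-plane SLE through $0$ and $z$.
\end{itemize}
Thus $n$ is the image of $\mu_0$ under $(L,A)$.

An {\em excursion} outside a Jordan domain $B$ is a simple arc that meets $\overline B$ exactly at its endpoints. Suppose that we count the excursions $\beta$ of a $\mu$-loop. Then
\begin{equation}\label{resample}
\mbox{given $\beta$, the rest of the loop is an SLE in $\hat\C\setminus\beta$.}
\end{equation}
To see this, root the loop at a point of $\beta$ with weight $1/\ell(\beta)$, and follow it in both directions until it reaches $\overline B$.

\section{Some estimates}

\subsection{Crossings and lengths}

In this subsection all radii and diameters lie between two fixed powers of $\delta$.

\begin{lemma}\label{arms}
Restrict $\mu$ to the loops of diameter in $[R,2R]$ that meet a given disk of radius $R$. Take a bounded number of disjoint annuli with radii $r_i<R_i$, and $j_i\in\{1,2,3\}$. The measure of the loops that cross the $i$th annulus at least $2j_i$ times, for each $i$, is
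\[ \prec\prod_i(r_i/R_i)^{(9j_i^2-1)/12}. \]
The same bound holds in the following situations.
\begin{itemize}
\item[(a)] For SLE in $\Disk$ and annuli in $B(0,3/4)$, uniformly in the endpoints. Moreover, the probability that the SLE meets $B(0,r)$ and that an independent Brownian motion from $0$ leaves $\Disk$ without hitting it is $\prec r^2$.
\item[(b)] For two independent loops, whose crossings are counted together, on the event that they are disjoint, that both separate two given points, and that both stay at distance $\delta^C$ from these points.
\item[(c)] For the projection of a loop to $\C/2\pi i\Z$, on the event that its translates by $2\pi i\Z$ are disjoint.
\end{itemize}
In (b) and (c), it suffices that the loops (with the domains that they bound away from each other) can be made disjoint by homeomorphisms that move points by $o(\min r_i)$.
\end{lemma}

\Pf Write $\omega$ as the boundary of a Brownian loop seen from a point $p$. We take $p=\infty$, except in (b), where we take the given point that lies beyond the other loop. In (b) the two Brownian loops are then disjoint. The Brownian loops involved have total mass $\prec1$. The number of their crossings of an annulus of ratio at least two has a geometric tail on a scale $\prec 1$.

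If $\omega$ crosses an annulus $2j$ times, then $j$ paths in the component of $p$ cut the annulus into $j$ sectors, each containing a crossing of $\omega$. The winding number of the Brownian loop is the same on all these paths. Hence the Brownian loop crosses each sector an even number of times. If it does not cross a sector, then some radius is reached in that sector both by a Brownian arc from the inner circle and by one from the outer circle. We can therefore cut the annulus near at most $j$ dyadic radii in such a way that each piece is crossed by $j$ mutually disjoint pairs of Brownian arcs. When $j=1$, we get a pair that does not disconnect the two circles.

There are $\prec1$ choices for the radii and for the arcs. Given their endpoints and the rest of the loop, the crossing arcs are independent. Away from the two circles, their laws have densities $\prec1$ with respect to that of Brownian motion. The bound now follows from the values $\xi(2,0)=2/3$, $\xi(2,2)=35/12$ and $\xi(2,2,2)=20/3$ of the Brownian exponents \cite{LSWexp}. For (a), use the Poisson excursions, closed up along the boundary, and the value $\xi(2,1)=2$.

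For the last assertion, note that a Brownian path that hits another one immediately surrounds the hitting point. Thus an intersection almost surely persists under all small perturbations. By compactness of the set of starting points, the bound for an annulus of fixed ratio $K$ persists under sufficiently small perturbations. Multiply these bounds over consecutive annuli, using the Markov property, and let $K$ grow.
\endpf

The proof also shows that the number of crossings of $\omega$ itself has all its moments $\prec1$.

\begin{lemma}\label{length}
Outside a negligible set, the loops in $B(0,\delta^{-C})$ of diameter at least $\delta^C$ satisfy
\[ \ell(B(z,r))\prec r^{4/3},\qquad {\rm area}\{w\in B(z,r):\dist(w,\omega)\le s\}\prec s^{2/3}r^{4/3} \]
for all $z$ and all $\delta^C\le s\le r$. The same holds for SLE in $\Disk$, inside $B(0,1/2)$. Furthermore, $\bar\mu[\diam^p;L\le1]<\infty$ for all $p>2$.
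\end{lemma}

\Pf It is enough to consider polynomially many $z,r,s$, and loops of diameter at least $10r$. Apply (\ref{resample}) to an excursion outside $B(z,2r)$ of diameter at least $r$. The first two assertions then follow from the moment bounds of Section 2 and Markov's inequality.

Let $Y$ be the length of one arm of two-sided whole-plane SLE through $0$ and $1$. Zhan \cite{Zholder} shows that the diameter of an arc of unit length, for the version through $0$ and $\infty$, has all its moments finite. By scaling and a M\"obius map, $Y$ has all its negative moments finite. The Garsia--Rodemich--Rumsey inequality bounds $\bar\mu[\diam^p;L\le1]$ by a constant times
\[ \int|z|^{p-4/3}\;\E\big[(|z|^{4/3}Y)^{-p/2-1};\,|z|^{4/3}Y\le1\big]\,d^2z, \]
which is finite.
\endpf

\subsection{Exploring a loop towards a point}\label{s.explore}

Consider an SLE in a domain that contains $0$. By reversibility we may reveal it from either end, and what remains is an SLE. We reveal it from both ends at once, at equal rates as seen from $0$. This is the limit of alternating explorations with small steps; see \cite{HL,Ztwo} for such constructions. Choose time so that the complement of the explored part has conformal radius $e^{-t}$ at $0$. Let $g_t$ map this complement onto $\Disk$, with $g_t(0)=0$ and $g_t'(0)=e^t$. Let $\F_t$ be the filtration, and let $\tau$ be the time at which the two ends meet.

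Let $\Theta_t=(\theta_1,\theta_2)$ be the arguments of the images of the tips, with $\theta=\theta_2-\theta_1\in(0,2\pi)$, and put $\bar\theta=(\theta_1+\theta_2)/2$. When only the first end grows, the generator of $\Theta$ is $\frac43\p_1^2+\cot(\theta/2)(\frac53\p_1+\p_2)$ \cite{SW}. Averaging over the two ends gives
\[ \tfrac43\,\p_\theta^2-\tfrac23\cot(\theta/2)\,\p_\theta+\tfrac13\,\p_{\bar\theta}^2 . \]
Let $P_t$ be its semigroup, killed when $\theta$ reaches $0$ or $2\pi$.

We say that a function has {\em spin} $j$ if a rotation by $s$ multiplies it by $e^{-ijs}$. It is {\em even} or {\em odd} according to its behavior when the two ends are exchanged. The function $G_j=e^{-ij\bar\theta}\sin^2(\theta/2)$ has spin $j$. Note that $G_0$ is even and $G_1$ is odd. After conjugation by $G_0$, the $\theta$-part of the generator becomes $\frac43\p_\theta^2+2\cot(\theta/2)\p_\theta-\frac23$. Its eigenfunctions are Gegenbauer polynomials in $\cos(\theta/2)$, with eigenvalues $-\frac23-\frac13m(m+3)$, $m\ge0$. Hence, if $h$ is bounded and has spin $j\in\{0,1\}$,
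\begin{equation}\label{gap}
P_th=c(h)\,e^{-(2+j)t/3}\,G_j+O(e^{-2t}\|h\|_\infty),\qquad|c(h)|\le C\|h\|_\infty .
\end{equation}
The coefficient $c(h)$ vanishes if $h$ and $G_j$ have opposite parities.

We apply this to loops. Let $\lambda=\delta^\eta$, where $\eta>0$ is small. The exponents $c,C$ below do not depend on $\eta$. Orient the loop at random, and let $\nu$ be the measure obtained from $\mu$ by counting the excursions outside $B(0,\lambda^2)$ of diameter at least $\lambda/4$. If $N$ is their number, then $\nu/N$ gives back $\mu$ on $\{N\ge1\}$. By (\ref{resample}), we can explore the rest of the loop. We look at the integer times between $t_0=\lceil3\log(1/\lambda)\rceil$ and $T=\lfloor\log(1/\delta)\rfloor-C_0$, where $C_0$ is a large constant.

Let $d_t$ be the largest distance from $0$ to a point of the unexplored part. In one unit of time each end alone has capacity at least $1/2$, so both ends have visited $B(0,Ce^{-t})$ by time $t$. Lemma \ref{arms} therefore gives
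\begin{equation}\label{escape}
\nu(\tau>t,\ d_t\ge x)\prec\lambda^{-C}x^{2/3}(xe^t)^{-35/12},\qquad e^{-t}\le x\le\lambda/8 .
\end{equation}

Call a function $\Psi$ of the loop {\em regular} if it is bounded by a power of $\delta$ and if, outside a negligible set, it has the following two properties. First, $\Psi\prec\lambda^{-C}$. Second, $\Psi$ changes by $\prec\lambda^{-C}x^{4/3}$ when an arc is modified inside $B(0,x)$, for $\delta\le x\le\lambda^2$. Write $\Psi_t=\nu(\Psi\,|\,\F_t)$. Resampling the unexplored part and using (\ref{escape}), we get
\begin{equation}\label{regular}
\nu(|\Psi-\Psi_t|;\,\tau>t)\prec\lambda^{-C}e^{-2t}.
\end{equation}
Such a modification hardly affects $r(a)$ when $|a|\ge\lambda$ and $\dist(a,\omega)\le C\delta$:
\begin{equation}\label{beurling}
\log r(a)\mbox{ changes by at most }C\delta x/\lambda^2 .
\end{equation}
Indeed, removing $B(0,x)$ from $\Omega(a)$ lowers $\log r(a)$ by at most the probability to reach this disk from $a$, times the maximum on it of the Green's function with pole at $a$. By Beurling's estimate at both ends, each factor is $O((\delta x)^{1/2}/\lambda)$.

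The next lemma says that local quantities with the right symmetries all act on regular functions through the single functional
\[ J(\Psi)=\nu(e^TG_1(\Theta_T)\,\Psi;\,\tau>T). \]

\begin{lemma}\label{local}
Let $1<p<2$. Suppose that $X$ vanishes unless $\tau>T$, that $X\prec Ke^{pT}$, and that on $\{\tau>t\}$,
\[ \nu(X\,|\,\F_t)=\alpha_t(\Theta_t)+O_\prec(Ke^{pt}),\qquad t_0\le t\le T . \]
Suppose that the $\alpha_t$ are all odd with spin $1$, or all even with spin $1$, or all odd with spin $0$. Then there is a number $c(X)\prec Ke^{(p-1)T}$, which is zero in the last two cases, such that for all regular $\Psi$,
\[ \nu(X\Psi)=c(X)J(\Psi)+O_\prec\big(K\lambda^{-C}\nu(|\Psi|)^{1-p/2}\big). \]
Also, $J(\Psi)\prec\lambda^{-C}$.
\end{lemma}

\Pf Put $h_t=\alpha_t-P_1\alpha_{t+1}$ for $t<T$, and $h_T=\alpha_T$. Since $\nu(X\,|\,\F_t)$ is a martingale and $\Theta_t$ has a positive density, $\|h_t\|_\infty\prec Ke^{pt}$. Apply (\ref{gap}) to $\alpha_t=\sum_{s\ge t}P_{s-t}h_s$, and set $c(X)=\sum_{s=t_0}^Tc(h_s)e^{-s}$. The remainders add up to $O_\prec(Ke^{pt})$ because $p<2$. So do the added terms with $s<t$, because $p>1$. Hence
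\[ \nu(X\,|\,\F_t)=c(X)\,e^tG_1(\Theta_t)+O_\prec(Ke^{pt}). \]
Now write $\Psi$ as the sum of $\Psi_{t_0}$, of the increments $\Psi_t-\Psi_{t-1}$, and of $\Psi-\Psi_T$. By (\ref{regular}), the term of index $t$ has $L^1$ norm $\prec\min(\lambda^{-C}e^{-2t},\nu(|\Psi|))$ on $\{\tau>t\}$. Both claims follow, since $e^tG_1(\Theta_t)1_{\tau>t}$ is a martingale.
\endpf

\subsection{Length seen from one side}

Let $\psi$ be a smooth function on $\R$ that is constant near $-\infty$ and vanishes near $+\infty$. Put
\[ \rho_\psi(a)=\delta^{-2/3}\,\psi\big(\log(r(a)/\delta)\big). \]
For a signed measure, let $\|\cdot\|$ be the norm dual to the $C^{1/4}$ norm.

\begin{lemma}\label{marks}
There is a constant $c_\psi$, which is positive if $\psi\ge0$ and $\psi\ne0$, such that for both signs
\[ \int_{\diam\in[1,2]}\big\|\rho_\psi\,1_{\sigma=\pm1}\,d^2a-c_\psi\,\ell\big\|^2\,d\bar\mu\le C\delta^c . \]
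\end{lemma}

\Pf We adapt the second moment argument of \cite{LR}. We may replace inside and outside by left and right. Let $m_\delta(a)=\delta^{-2/3}1\{\dist(a,\omega)\le\delta\}$. Let $\Delta$ be one of $\rho_\psi1_{\rm left}-c_\psi m_\delta$, $\rho_\psi1_{\rm right}-c_\psi m_\delta$ and $m_\delta-m_{\delta/2}$. By (\ref{gap}), the one-point estimate of Section 2 and symmetry, we can choose $c_\psi$ so that in all three cases
\[ |\nu(\Delta(0)\,|\,\F_t)|\le Ce^{2t/3}(\delta e^t)^c . \]

Let $w\ge0$ be a function of the loop that is Lipschitz for the Hausdorff distance, and is supported on loops of diameter at least $1/2$ in a bounded region. Let $|a|\ge\lambda$ and $\Psi=\Delta(a)w/N$. Let $\omega'$ be obtained by resampling the part that is unexplored at time $T/2$. By the last display and Lemma \ref{arms}, the $\nu$-integral of $\Delta(0;\omega)\Psi(\omega')$ is $\prec\lambda^{-C}\delta^c$.

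If both unexplored parts stay in $B(0,\delta^{1/4})$, then by (\ref{beurling}), $\Psi(\omega)-\Psi(\omega')$ is $O(\delta^{1/4-2/3})$, and it vanishes unless $a$ is within $C\delta$ of the loop. Otherwise, one of the loops crosses the annulus with radii $C\delta^{1/2}$ and $\delta^{1/4}$ four times, which gains a factor $\delta^{9/16}$ in Lemma \ref{arms}. Hence $\mu(\Delta(0)\Delta(a)w)\prec\lambda^{-C}\delta^c$.

The same holds at any two points at distance at least $\lambda$, and closer pairs contribute $\prec\lambda^{4/3}$ after integration. Fixing a small $\eta$, we get $\mu(w\,|\int h\Delta|^2)\le C\delta^c$ whenever $|h|\le1$. For continuous $h$, summing over dyadic scales lets us replace $m_\delta$ by $\ell$. Finally, apply this to the elements of a partition of unity whose mesh is a small power of $\delta$.
\endpf

\section{One loop and two loops}

\subsection{Reconnection}

Fix a round disk $B$. Let $m$ be the measure obtained from $\mu$ by counting excursions outside $B$. For an excursion $\beta$, let $Z_\beta$ be $Z_{\hat\C\setminus\beta}$ evaluated at the two ends of $\beta$.

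Given two disjoint excursions, label their ends $x_1,\dots,x_4$ counterclockwise, so that $\beta_1$ joins $x_2$ to $x_3$ and $\beta_2$ joins $x_4$ to $x_1$. Choose a simply connected domain $U\supset B$ that is contained in $\hat\C\setminus(\beta_1\cup\beta_2)$ and agrees with this set near the four ends. Let $p$ be the probability that independent SLEs in $U$, from $x_1$ to $x_2$ and from $x_3$ to $x_4$, are disjoint. Put ${\cal Z}_U=p\,Z_U(x_1,x_2)Z_U(x_3,x_4)$.

\begin{lemma}\label{reconnect}
Count the pairs of excursions of a $\mu$-loop for which the rest of the loop lies in $U$. The resulting measure is
\[ c_0\,\frac{{\cal Z}_U}{Z_{\beta_1}Z_{\beta_2}}\;m(d\beta_1)\,m(d\beta_2), \]
where $c_0>0$ is a universal constant.
\end{lemma}

\Pf We use a commutation argument in the spirit of \cite{Dub}. Let $D\supset B$ be simply connected, and consider SLE in $D$ between two points $a,b\in\p B\cap\p D$. Count those of its excursions $\beta$, oriented from $x$ to $y$, for which $a,x,y,b$ are in counterclockwise order. Let $\alpha,\alpha'$ be the parts of the curve before and after $\beta$. Choose $U\subset D\setminus\beta$ as above, and put
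\[ M(d\beta)=\frac{Z_D(a,b)\,Z_\beta}{{\cal Z}_U}\;\Prob_D(d\beta;\ \alpha,\alpha'\subset U). \]
We claim that, where it is defined, $M$ does not depend on $U,D,a,b$.

Given $\beta$ and the event $\alpha,\alpha'\subset U$, each of $\alpha,\alpha'$ is an SLE in the complement of the other in $U$. They are therefore independent SLEs in $U$ conditioned to be disjoint. By restriction, $M$ does not change when $U$ is made smaller, so it does not depend on $U$. For the same reason it does not change when $D$ is replaced by a subdomain that contains $U\cup\beta$. Next,
\[ \frac{Z_D(a,b)}{Z_{U\setminus\alpha}(y,b)}\;\Prob_D(d\alpha\,d\beta;\ \alpha,\alpha'\subset U)=\frac{Z_U(a,x)}{Z_\beta}\;\Prob_U(d\alpha)\,M(d\beta). \]
The left side does not depend on $b$, by restriction for $\alpha'$ and the rule for changing the target. So $M$ does not depend on $b$. By reversibility it does not depend on $a$.

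Now take a small neighborhood $G$, from a countable family, of the closed region between $\beta$ and the arc $(x,y)$ of $\p B$. Shrink $D$ to the union of $B\cup G$ and of small neighborhoods of $a$ and $b$ in $D$. Move $a$ and $b$ along $\p B$ out of these neighborhoods, and then shrink $D$ to $B\cup G$. This proves the claim.

By (\ref{resample}), the measure in the lemma, multiplied by $Z_{\beta_1}Z_{\beta_2}/{\cal Z}_U$, equals $M(d\beta_1)m(d\beta_2)$. By symmetry it also equals $m(d\beta_1)M(d\beta_2)$. This holds on the open set of disjoint pairs that are oriented as above. Every oriented excursion forms such a pair with the small excursions near some point of $\p B$, and so do small excursions near distinct points. Hence $M=c_0m$. All disks are similar, so $c_0$ does not depend on $B$.
\endpf

\subsection{A quarter turn}

Let $U\supset B(z_0,2r)$ be simply connected, with boundary points $x_j$, $j\in\Z/4\Z$, in counterclockwise order. Let $\alpha,\alpha'$ be independent SLEs in $U$, from $x_j$ to $x_{j+1}$ and from $x_{j+2}$ to $x_{j+3}$. Put $Z_j=Z_U(x_j,x_{j+1})Z_U(x_{j+2},x_{j+3})$. For a smooth complex function $\xi$ supported in $B(z_0,r)$, let
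\[ p_j(\xi)=\Prob[({\rm id}+\xi)(\alpha)\cap\alpha'=\emptyset]. \]

\begin{lemma}\label{turn}
There are functions $E_j$ on $U$ with $Z_{j+1}E_{j+1}=-i\,Z_jE_j$ such that
\[ p_j(\xi)-p_j(0)=\Re\int\xi\,E_j\,d^2z+O(k^2) \]
when $k=\|\nabla\xi\|_\infty$ is small. The integral is $O(k)$, and the implied constants are universal.
\end{lemma}

\Pf Take $j=1$ and condition on $\alpha$. Let $D$ be the component of $U\setminus\alpha$ adjacent to $x_3$ and $x_4$. Let $\varphi$ map $D$ onto the strip $\{0<\Im\zeta<\pi\}$, sending these two points to its ends, and put $q=(\varphi')^2$. The probability that $\alpha'$ avoids $\alpha$ is $Y=e^{-5l/8}$, where $l=\log(H_U/H_D)(x_3,x_4)$. Here $l$ is the excess of the length of the strip $D$ over that of the strip $U$.

Let $\varphi_0$ be the corresponding map for $U$. Its real part has bounded oscillation on $B(z_0,r)$. Apply Julia's lemma to $\varphi_0\circ\varphi^{-1}$ at both ends of the strip. It shows that $\varphi(D\cap B(z_0,r))$ has width at most $l+C-2\log\sin y$ at height $y$. Hence
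\begin{equation}\label{julia}
\int_{D\cap B(z_0,r)}|q|\le\pi l+C .
\end{equation}
The map ${\rm id}+\xi$ has Beltrami coefficient $\bar\p\xi+O(k^2)$. Use $\Re\varphi$ and $\Im\varphi$ as test functions in Dirichlet's principle on a long rectangle. This bounds the change of $l$ from both sides, and shows that the change is $\frac2\pi\Re\int q\,\bar\p\xi+O(k^2(1+l))$. Since $Y=e^{-5l/8}$,
\[ p_1(\xi)-p_1(0)=-\frac5{4\pi}\,\Re\int N\,\bar\p\xi\;d^2z+O(k^2),\qquad N(w)=\E[Yq(w);\,w\in D]. \]
Thus $E_1=\frac5{4\pi}\bar\p N$.

We compute $N$ by means of a Coulomb gas integral, as is done for other observables in \cite{Dub,LV}. By conformal invariance, we can take for $U$ the upper half-plane, with $x_3<x_4<x_1$ and $x_2=\infty$. Products below are over the indices $1,3,4$. Let
\[ K=\frac{[(x_1-x_3)(x_1-x_4)]^{3/4}}{8i\,(w-x_1)^2}\int_{\bar w}^w(u-w)^4\prod_j(u-x_j)^{-3/2}\,du, \]
where the path crosses $\R$ to the right of $x_1$ and the powers are principal. We claim that for almost every $w$,
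\begin{equation}\label{N}
N(w)=q_0(w)\,K,\qquad q_0(w)=\frac{(x_4-x_3)^2}{(w-x_3)^2(w-x_4)^2}.
\end{equation}

Grow $\alpha$ from $x_1$ by the Loewner flow $g_t$. Let $X_j$ and $W$ be the images of the points, $X_1$ being the driving function. Let $Y_t,q_t$ be defined like $Y,q$ in the complement of $\alpha[0,t]$, and let $K_t$ be $K$ evaluated at $X_j,W$. Recall that, by It\^o's formula, for any points $z_j$ and real weights $e_j$, the process
\[ \prod_jg_t'(z_j)^{e_j(3e_j+2)/8}\,(g_t(z_j)-X_1)^{3e_j/4}\prod_{j<k}(g_t(z_j)-g_t(z_k))^{3e_je_k/4} \]
is a local martingale. Give the weights $1,1,-8/3,-2$ to $x_3,x_4,w,u$. The exponent of $g_t'(u)$ is one, so we can integrate in $u$ between $\bar w$ and $w$. This shows that $M_t=Y_tq_t(w)K_t$ is a local martingale. The weights $1,1,-7/3,-7/3$ at $x_3,x_4,w,\bar w$ give the positive local martingale
\[ M'_t=(g_t'(x_3)g_t'(x_4))^{\frac58}\,|g_t'(w)|^{\frac{35}{12}}\,(\Im W)^{\frac{49}{12}}\prod_{j<k}|X_j-X_k|^{\frac34}\prod_j|W-X_j|^{-\frac72}. \]

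To bound $K$, put $x_1=0$ and integrate along $|u|=|w|$. On this arc, for $x<0$, we have $|u-x|\ge|w-x|$. It follows that $|u-x|\ge\frac14|u-w|\,|x/w|^{1/2}$. Let $\phi_t=\arg(W-X_1)$, and let $r_t$ be the conformal radius at $w$. These two inequalities give respectively
\begin{equation}\label{Kbound}
|M_t|\le C\,M'_t\,r_t^{11/12}\sin^{-5}\phi_t,\qquad|K_t|\le C\phi_t^2 .
\end{equation}
Also $|q_t(w)|\le4r_t^{-2}$.

If $w\notin D$, then $\phi_t\to0$ and hence $M_t\to0$. If $w\in D$, then $X_3,X_4,W$ stay at bounded distance from each other, while $X_1-X_4\to\infty$. Then $K_t\to1$, because the integral of $u(u-1)^{-3/2}$ from $0$ around $1$ and back to $0$ is $8i$. So $M_\infty=Yq(w)1_{w\in D}$, which is integrable for almost every $w$ by (\ref{julia}).

Let $S$ be the first time at which both $r_t\le\varrho$ and $\sin\phi_t\ge s_0$. In the time scale $-\log r_t$, the angle $\phi$ is a radial Bessel process that is absorbed at $0$ and $\pi$. If $s_0$ is a small constant, it survives for a time $t$ in $\{\sin\phi<s_0\}$ with probability at most $Ce^{-3t}$. Hence $\sup_{t\le S}r_t^{-2}$ is integrable, and $M_0=\E[M_S]$. By (\ref{Kbound}), $\E[|M_S|;S<\infty]\le C\varrho^{11/12}M'_0$. Letting $\varrho\to0$ proves (\ref{N}).

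Only the lower limit of the integral depends on $\bar w$. Therefore, with $c$ an absolute complex constant,
\[ Z_1E_1=c\,(w-\bar w)^4\prod_{j<k}|x_j-x_k|^{3/4}\prod_j(w-x_j)^{-2}(\bar w-x_j)^{-3/2}. \]
For $j=2$, the displaced curve joins $x_3$ to $\infty$ and the other curve is on its right. This is the mirror image of the situation above. We get the same formula with $(x_j-\bar w)^{-3/2}$ in place of $(\bar w-x_j)^{-3/2}$. The ratio is $e^{-9\pi i/2}=-i$.
\endpf

\subsection{The loop equation}\label{s.loop}

If $V$ is holomorphic near a loop $\omega$, let $D_V\Phi$ be the complex derivative $\p_x$ of $\Phi(({\rm id}+xV)(\omega))$ at $x=0$. Thus $D_1$ corresponds to translations. Suppose that $\phi$ maps $\Disk$ conformally onto $\Omega(a)$ with $\phi(0)=a$, and let $v=1/\phi'$. Hadamard's formula reads
\begin{equation}\label{hadamard}
2\,D_V\log r(a)=\frac1{2\pi i}\oint V(\phi(\zeta))\,v(\zeta)\,\frac{d\zeta}{\zeta^2},
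\end{equation}
where the contour is a circle of radius close to one.

Fix $a_1\ne a_2$ and let
\[ V(z)=\log\frac{z-a_1}{z-a_2}. \]
We consider two kinds of objects.
\begin{itemize}
\item Single loops that do not separate $a_1$ from $a_2$. On such a loop $V$ has a continuous branch, and we put $y=L^{-1}\int\Im V\,d\ell$. We also put $\sigma=\sigma(a_1)$ and $r_j=r(a_j)$.
\item Pairs of disjoint loops $\omega_1,\omega_2$ that both separate $a_1$ from $a_2$, with $\omega_1$ on the side of $a_1$. We put $\sigma=\sigma(a_1;\omega_1)\sigma(a_2;\omega_2)$ and $r_j=r(a_j;\omega_j)$. The length is $L_1+L_2$, and the area is $|A_1+\sigma A_2|$.
\end{itemize}
In both cases let $\Pi$ be the perimeter of the convex hull. Let $\Phi$ be $\sigma$ times a smooth compactly supported function of $(r_1,r_2,L,A,\Pi)$, with $L>0$ and $0<r_j<|a_1-a_2|/10$ on its support.

\begin{proposition}\label{loopeq}
There is a universal constant $c_1=\pm2\pi c_0$ such that
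\[ \int_{\rm single\ loops}[D_V\Phi-D_1(iy\Phi)]\,d\mu=c_1\iint_{\rm pairs}D_1^{(2)}\Phi\;d\mu\,d\mu, \]
where $D^{(2)}_1$ translates $\omega_2$ only.
\end{proposition}

The integrand on the left does not depend on the branch of $V$.

\medbreak

\Pf The coordinate $u=V(z)$ identifies $\hat\C\setminus\{a_1,a_2\}$ with $\C/2\pi i\Z$. A single loop lifts to the boundary of a closed Jordan domain $K$ in the $u$-plane, with $K\cap(K-2\pi i)=\emptyset$. By conformal restriction, the lifts are distributed according to $\mu$ under this constraint. Choose a smooth compactly supported $\vartheta$ with
\[ \sum_k\vartheta(y+2\pi k)=1,\qquad\sum_k(y+2\pi k)\,\vartheta(y+2\pi k)=0; \]
a mollified tent function will do. Summing over branches shows that the left side in the proposition is the integral of $D_V(\vartheta(y)\Phi)$ over all lifts. Write $\Psi=\vartheta(y)\Phi$ for lifts and $\Psi=\Phi$ for pairs.

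We now drop the disjointness constraints. A lift is then a closed curve in the $z$-plane that lies on several sheets. To extend $\Psi$, define $r_j$ from the complement of this curve, let $A$ be the absolute value of the integral of its winding number, and let $\sigma=1$ exactly when $K$ contains a point above $\infty$. For a small vector field $\xi$ in the $z$-plane, let $1_\xi$ be the indicator of
\[ ({\rm id}+\xi)(K-2\pi i)\cap K=\emptyset,\quad\mbox{respectively}\quad({\rm id}+\xi)(\overline{\Omega(a_2;\omega_2)})\cap\overline{\Omega(a_1;\omega_1)}=\emptyset . \]

Let $x\in\C$ have small modulus $\eps$. The relevant lifts lie in a fixed vertical strip, so $\sup|u|$ has an exponential tail. We discard the negligible set where it exceeds $\log^2\eps$. The map $z\mapsto z+xV(z)$ then lifts to a conformal map near $K$, and so it preserves $\mu$. The image satisfies the constraint exactly when $1_\xi=1$, for a field $\xi=2\pi ix+O(\eps^2)$. For pairs, we translate $\omega_2$ by $x$ and take $\xi=x$. Let $\Psi^x$ be the value of $\Psi$ after the move. In both cases, invariance of the measure gives
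\begin{equation}\label{flux}
\int(\Psi^x-\Psi)\,1_0=-\int\Psi^x\,(1_\xi-1_0)+o(\eps).
\end{equation}

Call {\em contact} a point of the curve that is within $C\eps$ of another sheet, or of the other loop. If there is no contact, then $1_{\xi'}=1_0$ for all the fields $\xi'$ used below. If some $1_{\xi'}$ equals one, then the last part of Lemma \ref{arms} applies. (For lifts, we use here Brouwer's lemma: a closed Jordan domain that is disjoint from its image under an orientation-preserving homeomorphism of the plane without fixed points is disjoint from all its iterates.) Among these configurations, we get the following bounds.
\begin{itemize}
\item Those with a contact have measure $\prec\eps^{11/12}$.
\item Those with two contacts at distance at least $s$ have measure $\prec\eps^{11/12}(\eps/s)^{11/12}$.
\item Those with six crossings of an annulus with radii $s<s'$ around a contact have measure $\prec\eps^{11/12}(s/s')^{15/4}$.
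\end{itemize}
By Beurling's estimate and Lemma \ref{length}, outside a negligible set, $\Psi$ changes by $\prec s^{1/2}$ under a modification in a disk of radius $s\ge\eps$, and $\Psi^x-\Psi\prec\eps^{1/2}$. So we may replace $\Psi^x$ by $\Psi$ on the right of (\ref{flux}).

The left side of (\ref{flux}) is $2\,\Re(xI)+o(\eps)$, where $I$ is the corresponding integral in the proposition. For pairs this is clear. For lifts, let $w$ be the least distance between two sheets. The set $\{w\le\eps^{0.9}\}$ contributes $\prec\eps^{0.5+0.825}$. On its complement the loop stays simple during the move, and $V$ is single-valued within distance $cw$ of it. Apply Stokes' formula to (\ref{hadamard}), with a cutoff at that distance. By Koebe's theorem, the preimage of this neighborhood in $\Disk$ has area $O(w^{1/2})$. The derivative of $\log r_j$ is therefore $O(w^{-1/2}\sup|V|)$. This is integrable by Lemma \ref{arms}, and dominated convergence applies.

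It remains to compare the right sides of (\ref{flux}) in the two cases. Let
\[ s_1=\eps^{0.35},\qquad s_2=\eps^{0.25},\qquad s_3=\eps^{0.2}. \]
Let $\chi_z$ be the translate to $z$ of a function $0\le\chi\le1$ that equals one on $B(0,s_2-s_1)$, vanishes outside $B(0,s_2)$, and has gradient $O(1/s_1)$. If the set of contacts has diameter at most $s_1$, then
\[ 1_\xi-1_0=\Big(\int\chi\Big)^{-1}\int(1_{\chi_z\xi}-1_0)\,d^2z+O(s_1/s_2). \]
In general the error is $O(s_2^{-2})$. It vanishes unless there is a contact and one of the indicators equals one.

Fix $z$, and let $B=B(z,2s_2)$ and $B'=B(z,s_3)$. Suppose that $1_{\chi_z\xi}\ne1_0$, that there is no contact outside $B$, and that $B'\setminus B$ is crossed only four times. Then the configuration has the following form. It consists of two disjoint excursions $\beta_1,\beta_2$ outside $B$ that leave $B'$, and of two arcs $\alpha,\alpha'$ in the component $U$ of $B'\setminus(\beta_1\cup\beta_2)$ that contains $B$. For lifts, $\alpha$ is on the sheet just above that of $\alpha'$. For pairs, $\alpha\subset\omega_2$. On configurations of this form, $1_{\chi_z\xi}$ is the indicator that $({\rm id}+\chi_z\xi)(\alpha)$ avoids $\alpha'$.

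We keep only these configurations. We also replace $\Psi$ by its value for a fixed choice of the inner arcs. Up to the same error, this value (summed over lifts) is the same function of $(\beta_1,\beta_2)$ in both cases. The total error made so far is
\[ \prec\eps^{11/12}\big[s_1/s_2+s_2^{-2}(\eps/s_1)^{11/12}+(s_2/s_3)^{15/4}+s_3^{1/2}\big], \]
which is $o(\eps)$.

The same pairs $(\beta_1,\beta_2)$ occur in both cases, namely those for which each $\beta_j$, closed up in $B$, separates $a_1$ from $a_2$. Label their ends counterclockwise so that, for lifts, $\alpha$ joins $x_1$ to $x_2$. All these pictures are related by orientation-preserving homeomorphisms of the cylinder that fix its two ends. Hence, for pairs, $\alpha$ always joins $x_2$ to $x_3$, or always joins $x_4$ to $x_1$.

By (\ref{resample}) and restriction, $\alpha$ and $\alpha'$ are conditionally independent SLEs in $U$. The measure of $(\beta_1,\beta_2)$ is $m(d\beta_1)m(d\beta_2)/(Z_{\beta_1}Z_{\beta_2})$ times a factor. For pairs this factor is $Z_2$, by (\ref{resample}). For lifts it is $c_0Z_1$, by Lemma \ref{reconnect}. Now apply Lemma \ref{turn}. The two main terms are
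\[ c_0\,\Re\Big(2\pi ix\int\chi_z\,Z_1E_1\Big)\qquad\mbox{and}\qquad\Re\Big(\mp ix\int\chi_z\,Z_1E_1\Big), \]
and their ratio is $\mp2\pi c_0$. The mass of the pairs $(\beta_1,\beta_2)$ is $\prec s_2^{4/3}$, so the remainders contribute $\prec s_2^{-2/3}(\eps/s_1)^2$, which is $o(\eps)$. Since the argument of $x$ is arbitrary, the proposition follows.
\endpf

\section{Length and area}

\subsection{Sliding an arc}

We now superpose the vector fields $V$, with $a_1$ and $a_2$ at distance of order $\delta$ from the loop. Inside and outside points get opposite signs. In the limit, this produces the rigid motions described in the introduction.

Fix a smooth function $f(L,A)$ with compact support in $(0,\infty)\times\R$. Fix a smooth compactly supported $\psi\ge0$ with $c_\psi=1$, and write $\rho=\rho_\psi$ and $\dot\rho=\rho_{\psi'}$. As before, $\lambda=\delta^\eta$ with $\eta$ small. Let $\chi_0$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
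\[ \chi(a)=\chi_0(|a|/\lambda)-\chi_0(\lambda|a|),\qquad k(a)=\chi(a)/\bar a . \]
Then $\p k=\pi(\varphi_\lambda-\varphi_{1/\lambda})$, where $\varphi_x$ is a radial probability density on $\{x\le|a|\le2x\}$.

Apply Proposition \ref{loopeq} to $\Phi=\sigma\rho(a_1)\rho(a_2)f(L,A)(1-\chi_0(\delta\Pi))$. By Lemma \ref{length}, outside a negligible set, a contributing loop (or the larger loop of a pair) has $\diam\prec1$ and $1/\diam\prec1$. So the last factor of $\Phi$ and its derivative have a negligible effect, and we omit them from the notation. Multiply by $k(a_2-a_1)$, put $a_1=0$, and integrate over $a_2$.

On the right, translating $\omega_2$ only affects $\rho(a_2)$. An integration by parts gives $\pi c_1(W(\lambda)-W(1/\lambda))$, where
\[ W(x)=\int\varphi_x(a)\iint_{\rm pairs}\sigma\,\rho(0;\omega_1)\,\rho(a;\omega_2)\,f\;d\mu\,d\mu\;d^2a . \]

On the left, we can equally well integrate over $\bar\mu$ and over both points. Let $\p_j$ be the complex derivative in $a_j$. By translation invariance, $D_1=-\p_1-\p_2$. Take $\phi$ and $v$ as in (\ref{hadamard}) with $\phi(0)=a_1$, and let $\zeta_2=\phi^{-1}(a_2)$. Then
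\[ V(\phi(\zeta))=\int_0^{\zeta_2}\frac{d\tau}{\zeta-\tau}+h(\zeta),\qquad h_1:=h(0)=\log\frac{\zeta_2\,\phi'(0)}{a_2-a_1}, \]
where $h$ is holomorphic in $\Disk$. Define $-h_2$ in the same way from $-V$, with the two points exchanged. For a fixed loop, we add to the integrand the total derivatives $\p_j(k\,(h_j-iy)\Phi)$, $j=1,2$. It becomes
\begin{equation}\label{integrand}
k\,[D_V\Phi+\p_1(h_1\Phi)+\p_2(h_2\Phi)]+(\p k)\,(h_2-h_1)\,\Phi .
\end{equation}

Let us compute the terms in which the derivatives fall on $\rho(a_1)$ or $h_1$. Put
\[ I(\zeta)=\int_0^{\zeta}\frac{v(\tau)-v(0)-\tau v'(0)}{\tau^2}\,d\tau . \]
Formula (\ref{hadamard}) and direct differentiation give
\begin{gather*}
2D_V\log r(a_1)=I(\zeta_2)+h_1v'(0)-\frac{v'(0)}2-\frac{v(0)}{\zeta_2}+\frac1{a_2-a_1},\\
\p_1\log r(a_1)=-\frac{v'(0)}2,\qquad\p_1h_1=-v'(0)-\frac{v(0)}{\zeta_2}+\frac1{a_2-a_1}.
\end{gather*}
Hence $D_V\rho(a_1)+\p_1(h_1\rho(a_1))={\cal O}+(\rho+\dot\rho/2)/(a_2-a_1)$, where
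\begin{equation}\label{O}
{\cal O}=\frac{\dot\rho}2\,I(\zeta_2)-\Big(\rho+\frac{\dot\rho}2\Big)\frac{v(0)}{\zeta_2}-\Big(\rho+\frac{\dot\rho}4\Big)v'(0),
\end{equation}
and $\rho,\dot\rho$ are evaluated at $a_1$. The point $a_2$ gives the same contribution, by symmetry. The contribution of $\cal O$ is
\[ \Lambda({\cal O})=\int\sigma(0)\,f\int_{\Omega(0)}k(a_2)\,{\cal O}\,\rho(a_2)\,d^2a_2\;d\mu\qquad(a_1=0). \]
For the derivative of $f$, conformal covariance and Stokes' formula give
\[ D_VL=\frac23\int V'\,d\ell,\qquad D_VA=\int_{\rm inside}V'\,d^2z+\pi(\bar a_1-\bar a_2)\,1_{\sigma=1}. \]
The last term contributes $-\pi\int\p_Af\iint_{\rm inside}\chi(a_2-a_1)\rho(a_1)\rho(a_2)\,d\bar\mu$. By Lemma \ref{marks}, this tends to $-\pi\int L\,\p_Af\,dn$.

Now take real parts. The function $\p k$ is real, and
\[ \Re(h_1-h_2)=\log\big(|\zeta_2|^2\,r(a_1)\,r(a_2)/|a_1-a_2|^2\big), \]
where $1-|\zeta_2|=O(\delta/\lambda)$ by Beurling's estimate. Up to $o(1)$, each remaining term of (\ref{integrand}) is therefore the $\bar\mu$-integral of an expression of the form
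\begin{equation}\label{cancel}
\Big(\iint_{\rm inside}-\iint_{\rm outside}\Big)\,G(a_1,a_2)\,\rho_{\psi_1}(a_1)\,\rho_{\psi_2}(a_2).
\end{equation}
The kernel $G$ is the same on both sides, and its $C^{1/4}$ norm is $\prec\lambda^{-C}$ outside a negligible set. (For $\int V'd\ell$, smooth the Cauchy kernel at scale $c\delta$ and use Lemma \ref{length}.) By Lemma \ref{marks}, these terms are $O(\lambda^{-C}\delta^c)$. We have shown that
\begin{equation}\label{balance}
-\pi\int L\,\p_Af\,dn+2\,\Re\Lambda({\cal O})=\pi c_1\,(W(\lambda)-W(1/\lambda))+o(1).
\end{equation}
Both sides may be of order $\delta^{-2/3}$. We will see that all divergent terms are multiples of the single quantity
\[ S_\delta(f)=\int f\,\rho(0)\Big(\int_{\rm inside}\varphi_\lambda(a)\,d^2a\Big)d\mu . \]

\subsection{The one-loop term}

\begin{proposition}\label{oneloop}
If $\eta$ is small enough, there are numbers $b_\delta$ that do not depend on $f$ such that $\Lambda({\cal O})=b_\delta S_\delta(f)+o(1)$.
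\end{proposition}

\Pf We treat any ${\cal O}$ of the form (\ref{O}) whose three coefficients are functions $\rho_{\psi_i}$, with $\psi_i$ compactly supported. Write ${\cal O}(\zeta)$ for its value when $\zeta_2$ is replaced by $\zeta$. Our aim is to apply Lemma \ref{local}. Throughout the proof, $r(0)$ is of order $\delta$.

We start with two deterministic bounds. Koebe's theorem gives $|v(0)|+|v'(0)|\le C/\delta$, and Golusin's inequality \cite{Pom} gives
\begin{equation}\label{golusin}
\frac{|v(\zeta)|}{|\zeta|^2}\le\frac{r(0)}{|\phi(\zeta)|^2\,(1-|\zeta|^2)}.
\end{equation}
Let $y_0$ be a large fixed power of $\delta$. By (\ref{golusin}), ${\cal O}(\zeta)\prec\delta^{-5/3}$ for $1/2\le|\zeta|\le1-y_0$.

Next, suppose that $\zeta$ lies on the radius from $0$ to $\zeta_2$. There is a crosscut of diameter $O(r(\phi(\zeta)))$ through $\phi(\zeta)$ that separates the two ends of this geodesic \cite{Pom}. Thus $r(\phi(\zeta))\ge cw$, where $w\le c\delta$ is the least $s$ for which the loop crosses some annulus with radii $s$ and $c\delta$ four times. So $|v(\zeta)|\le C(1-|\zeta|)/w$. Combined with (\ref{golusin}), this gives
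\begin{equation}\label{neck}
|v(\zeta)|\le C\,\delta^{-3/4}\,w^{-1/4}\,(1-|\zeta|)^{-1/2}.
\end{equation}
By Lemma \ref{arms}, the integral of $w^{-1/4}$ is at most $\delta^{-C}$. If $|\zeta_2|>1-y_0$, we may therefore move $\zeta_2$ radially to modulus $1-y_0$, at a total cost $O(\delta)$.

{\em The position of $a_2$ does not matter.} Explore the loop as in \S\ref{s.explore}. Let $\Gamma_t\subset\p\Disk$ be the arc that $\phi$ maps onto the explored part, and let
\[ B_t=\{\zeta:\ \zeta/|\zeta|\in\Gamma_t,\ \ |\zeta|\ge1/2,\ \ y_0\le1-|\zeta|\le\max(|\Gamma_t|,y_0)\}. \]
When $|\Gamma_t|\ge1$, we drop the first condition. We claim that
\begin{equation}\label{osc}
\nu\big({\rm osc}_{B_t}{\cal O}\,\big|\,\F_t\big)\prec\delta^{1/3}e^{2t},\qquad t_0\le t\le T .
\end{equation}
We may assume that $\delta e^t$ is small. Suppose first that $|\Gamma_t|\ge y_0$. If $|\Gamma_t|<1$, every point of $B_t$ sees $\Gamma_t$ with harmonic measure at least $c$. By Beurling's estimate, $|\phi|\ge ce^{-t}$ on $B_t$. So (\ref{golusin}) gives
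\[ {\rm osc}_{B_t}{\cal O}\prec\delta^{-2/3}\big(\delta e^{2t}+|\Gamma_t|/\delta\big), \]
and this bound is trivially true if $|\Gamma_t|\ge1$. By Lemma \ref{arms}(a), the conditional expectation of $|\Gamma_t|1\{r(0)\le C\delta\}$ is $\prec(\delta e^t)^2$, as required. If $|\Gamma_t|<y_0$, then $B_t$ is an arc of length at most $y_0$. Where $|\phi|\ge ce^{-t}$, we use (\ref{golusin}) again. Elsewhere (\ref{neck}) holds, with $w$ defined from the annuli in $B(0,2ce^{-t})$, and Lemma \ref{arms}(a) bounds the conditional expectation of $w^{-1/4}$. This proves (\ref{osc}).

Let $\zeta^t$ be the point of modulus $1-y_0$ in the direction of the midpoint of $\Gamma_t$, and put $X={\cal O}(\zeta^{t_0})$. Note that $\zeta^{t_0}\in B_t$ for all $t$. Consider the first integer $t\ge t_0$ with $d_t\le\lambda/8$. Then $a_2$ sees the explored part with harmonic measure more than $1/2$, so that $\zeta_2\in B_t$. If $t>t_0$, the piece explored between $t-1$ and $t$ leaves $B(0,\lambda/8)$. This is an $\F_t$-measurable event, of measure $\prec\lambda^{-C}e^{-35t/12}$ by (\ref{escape}). If $t>T$, we use ${\cal O}\prec\delta^{-5/3}$. Summing (\ref{osc}) over $t$, we see that replacing $\cal O$ by $X$ in $\Lambda({\cal O})$ costs $\prec\lambda^{-C}\delta^{1/3}$.

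Let $X^-=\pm X$, according to whether $0$ is on the left or on the right of the oriented loop. Let $\varsigma=1$ if the orientation is counterclockwise, and $\varsigma=-1$ otherwise. Then, up to the error above,
\begin{gather*}
\Lambda({\cal O})=\nu(X\Psi^+)+\nu(X^-\Psi^-),\\
\Psi^+=\frac f{2N}\int k\,\sigma\rho\,d^2a,\qquad\Psi^-=\frac{\varsigma f}{2N}\int k\,\rho\,d^2a .
\end{gather*}
By Lemma \ref{length} and (\ref{beurling}), both $\Psi^\pm$ are regular. By Lemma \ref{marks}, $\nu(|\Psi^+|)\le\lambda^{-C}\delta^c$.

{\em Dependence on the explored part.} By (\ref{osc}), we may compute $\nu(X\,|\,\F_t)$ from ${\cal O}(\zeta^t)$. Put $\hat\phi=g_t\circ\phi$. Then $v=H(\hat\phi)/\hat\phi'$, where
\[ H(u)=g_t'(g_t^{-1}(u))=e^t\,(1+\beta_tu+O(u^2)),\qquad|u|\le1/2, \]
and $|\beta_t|\le C$. Replace $H$ by $e^t(1+\beta_tu)$. This does not affect $v(0)$ and $v'(0)$. It changes $I(\zeta^t)$ by $\prec\delta e^{2t}$, as one sees by applying (\ref{golusin}) to $\hat\phi$, and also to $\phi$ where $|\hat\phi|>1/2$. What remains is an affine function of $\beta_t$, whose coefficients depend only on the image in $\Disk$ of the unexplored curve. By (\ref{golusin}), the coefficient of $\beta_t$ is $\prec\delta^{-2/3}e^t$. It is nonzero with conditional probability $O((\delta e^t)^{2/3})$. Hence
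\begin{equation}\label{affine}
\nu(X\,|\,\F_t)=p_t(\Theta_t)+\beta_t\,q_t(\Theta_t)+O_\prec(\delta^{1/3}e^{2t}),\qquad q_t\prec e^{5t/3}.
\end{equation}
Here $p_t$ has spin $1$, $q_t$ has spin $0$, and both are even. The same holds for $X^-$, with odd functions.

For $X$, Lemma \ref{local} applies with $\alpha_t=p_t$, $K=1$ and $p=5/3$. It gives $\nu(X\Psi^+)\prec\lambda^{-C}\delta^c$.

For $X^-$, write (\ref{affine}) at time $t+s$, where $s=\lfloor(T-t)/8\rfloor$, and condition on $\F_t$. By the chain rule, $\beta_{t+s}-e^{-s}\beta_t$ is a function of the path of $\Theta$ on $[t,t+s]$. Since $q_{t+s}$ is odd, (\ref{gap}) gives $P_sq_{t+s}\prec e^{-2s}e^{5(t+s)/3}$. So $\nu(X^-\,|\,\F_t)$ is an odd function of $\Theta_t$ with spin $1$, up to an error
\[ \prec e^{5t/3}e^{-4s/3}+\delta^{1/3}e^{2t}e^{4s/3}\prec\delta^{1/6}e^{11t/6}. \]
Lemma \ref{local} applies with $K=\delta^{1/6}$ and $p=11/6$. We conclude that
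\begin{equation}\label{rankone}
\Lambda({\cal O})=c({\cal O})\,J(\Psi^-)+O(\lambda^{-C}\delta^c),
\end{equation}
where $c({\cal O})\prec\delta^{-2/3}$ does not depend on $f$, and $J(\Psi^-)\prec\lambda^{-C}$ does not depend on $\cal O$.

{\em Identification of $J$.} Let $\Xi$ be smooth, equal to $0$ near $-\infty$ and to $1$ near $+\infty$. The quantity
\[ {\cal O}'=\delta^{-2/3}\,\p_1\,\Xi\big(\log(r(a_1)/\delta)\big)=-\tfrac12\,\rho_{\Xi'}\,v'(0) \]
is of the form that we have treated. Compute $\Lambda({\cal O}')$ by integrating by parts in $a_1$, and then replace $\Xi$ by $1$. The error has the form (\ref{cancel}), with $\psi_1=1-\Xi$. For either side $\Omega$ of a loop of diameter less than $1/(2\lambda)$ that passes near $0$, we have $\sigma\int_\Omega(\varphi_\lambda-\varphi_{1/\lambda})=\int_{\rm inside}\varphi_\lambda$. Hence
\[ \Lambda({\cal O}')=\pi\,\delta^{-2/3}S_\delta(f)+O(\lambda^{-C}\delta^c). \]
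Lemma \ref{odd} below shows that $S_\delta(f)\to n(f)$. Taking one $f$ with $n(f)>0$, we get $1/c({\cal O}')\prec\delta^{2/3}\lambda^{-C}$, and so $c({\cal O})/c({\cal O}')\prec\lambda^{-C}$. Comparing (\ref{rankone}) for $\cal O$ and for ${\cal O}'$ completes the proof.
\endpf

\subsection{The two-loop term}

Let $\Omega'$ denote the side of the loop that does not contain $0$.

\begin{lemma}\label{odd}
Suppose that $|h(r)|+|rh'(r)|\prec\max(r,\delta)^{-2/3}$ for $r\le C\lambda$. Then
\[ \int f\,\sigma(0)\,\rho(0)\Big(\int_{\Omega'}\varphi_\lambda(a)\,h(r(a))\,d^2a\Big)d\mu\longrightarrow0 . \]
Consequently, $S_\delta(f)\to n(f)$.
\end{lemma}

\Pf Use the exploration of \S\ref{s.explore}, with $\lambda$ replaced by a small power $\lambda_0$ of $\lambda$. Let $X$ be $\rho(0)$ times the inner integral, with the sign $\pm$ according to whether $0$ is on the left or on the right. By Lemma \ref{length}, the inner integral is $\prec\lambda^{-2/3}$ outside a negligible set, on which we put $X=0$. Since $\nu(\rho(0)\,|\,\F_t)\le Ce^{2t/3}$, we have $\nu(X\,|\,\F_t)\prec\lambda^{1/3}e^{5t/3}$ when $\lambda e^t\ge c$. For these $t$ we take $\alpha_t=0$.

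When $\lambda e^t<c$, make the change of variables $a=g_t^{-1}(u)$. The conformal radius gets multiplied by $|(g_t^{-1})'(u)|$. Now replace $g_t^{-1}$ by $u\mapsto e^{-t}u$. By Koebe's theorem and Lemma \ref{length}, this changes the inner integral by $\prec\lambda e^t\lambda^{-2/3}$, outside a set of negligible conditional probability. The new quantity depends only on the curve in $\Disk$. Its conditional expectation $\alpha_t$ is odd and has spin $0$.

Lemma \ref{local} applies with $K=\lambda^{1/3}$, $p=5/3$ and $\Psi=\varsigma f/N$. It bounds the integral by $O_\prec(\lambda^{1/3}\lambda_0^{-C})$, which tends to zero. For the last claim, note that
\[ \int_{\rm inside}\varphi_\lambda=1_{\sigma(0)=1}-\sigma(0)\int_{\Omega'}\varphi_\lambda, \]
take $h=1$, and use Lemma \ref{marks}.
\endpf

Let $n_\delta$ be the image under $(L,A)$ of $\rho(0)1_{\sigma(0)=1}\,\mu$. Its total mass $|n_\delta|$ is a constant times $\delta^{-2/3}$.

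\begin{proposition}\label{twoloop}
One has $W(1/\lambda)-W(\lambda)=Q(f)+2\,|n_\delta|\,S_\delta(f)+o(1)$.
\end{proposition}

\Pf In $W(1/\lambda)$, outside a negligible set, both loops are much smaller than the distance between the two points. They are then automatically disjoint, and each surrounds its own point. Hence $W(1/\lambda)=\iint f(x+y)\,n_\delta(dx)\,n_\delta(dy)+o(1)$.

By Lemma \ref{marks} and scaling, $(|x|\wedge1)\,n_\delta$ converges to $(|x|\wedge1)\,n$ in total variation. Indeed, this holds for the loops of diameter in $[R,2R]$, and their contribution is at most $C\min(R,1/R)^{2/3}$. Moreover,
\begin{equation}\label{second}
|f(x+y)-f(x)-f(y)|\le C\,\|f\|_{C^2}\,(|x|\wedge1)(|y|\wedge1)\qquad\mbox{if }f(0)=0 .
\end{equation}
It follows that
\begin{equation}\label{far}
W(1/\lambda)=Q(f)+2\,|n_\delta|\,n_\delta(f)+o(1).
\end{equation}

By symmetry, $W(\lambda)$ is twice the contribution of the pairs in which $\omega_2$ has the smaller diameter. For these, $\sigma=\sigma(0;\omega_1)$. Suppose that $\diam\,\omega_2$ is of order $R$, and give each pair the weight $\rho\rho$. By Lemma \ref{arms}(b), these pairs have mass $\prec R^{-2/3}$ if $R\le\lambda$, and $\prec\lambda^{-2/3}(\lambda/R)^{9/4}$ if $\lambda\le R\prec1$. Replacing $f$ by $f(L_1,A_1)$ changes it by $\prec R^{4/3}$, and the total error is $\prec\lambda^{2/3}$. We may then remove the condition on the diameters, at a cost $\prec\lambda^{19/12}$.

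We can now integrate out $\omega_2$, which ranges over the loops in $\Omega'$ that separate $a$ from $\omega_1$. Let $M(x)$ be the $\mu$-integral of $\psi(\log r(0))$ over the loops in $B(0,x)$ that surround $0$. By conformal invariance, the result of the integration is
\[ \delta^{-2/3}M(r(a)/\delta)=:|n_\delta|-h(r(a)). \]
The function $M$ is bounded, and $M(\infty)-M(x)\le x^{-2/3+o(1)}$ by Lemma \ref{arms}. By scaling, $xM'(x)$ is the same integral with $\psi'$ in place of $\psi$, and that integral vanishes at $x=\infty$. Thus $h$ satisfies the hypothesis of Lemma \ref{odd}, and
\[ W(\lambda)=2\,|n_\delta|\int f\,\sigma(0)\,\rho(0)\Big(\int_{\Omega'}\varphi_\lambda\Big)d\mu+o(1)=2\,|n_\delta|\,(n_\delta(f)-S_\delta(f))+o(1). \]
Subtract this from (\ref{far}).
\endpf

\subsection{The Airy law}

\noindent{\bf Proof of Theorem \ref{main}.} Insert Propositions \ref{oneloop} and \ref{twoloop} into (\ref{balance}). We obtain numbers $b'_\delta$, independent of $f$, such that
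\[ \int L\,\p_Af\,dn-c_1Q(f)=b'_\delta\,S_\delta(f)+o(1). \]
Since $S_\delta(f)\to n(f)$, the numbers $b'_\delta$ converge, and the left side is a fixed multiple of $n(f)$. Replace $f$ by $f(R^{4/3}L,R^2A)$. The left side is multiplied by $R^{4/3}$, whereas $n(f)$ is multiplied by $R^{2/3}$. So the multiple is zero. This proves (\ref{closed}) for smooth $f$ with compact support in $(0,\infty)\times\R$.

Recall that $\bar\mu$ is obtained by integrating the law of the Brownian bridge of duration $t$ against $dt/(2\pi t^2)$ \cite{LW}. The length scales like $t^{2/3}$ and the area like $t$. The formula $\E[A]=\pi/5$ of \cite{GT} therefore gives
\begin{equation}\label{mean}
\int A\,e^{-sL}\,dn=\frac1{2\pi}\cdot\frac\pi5\cdot\frac3{2s}=\frac3{20\,s}.
\end{equation}

Now let $f=1-e^{-sL-gA}$ with $s>0$ and $g\ge0$, and let $F(s,g)=n(f)$. Then $Q(f)=-F^2$ and $\int L\,\p_Af\,dn=g\,\p_sF$. By (\ref{second}) and dominated convergence, (\ref{closed}) holds for $f\,\chi_0(L/\eps)$. Put $\chi_1=1-\chi_0$. For the remaining part $f\,\chi_1(L/\eps)$, the left side of (\ref{closed}) tends to zero with $\eps$. By scaling,
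\[ Q\big(f\,\chi_1(L/\eps)\big)=Q\big(\eps^{-1}f(\eps L,\eps^{3/2}A)\,\chi_1(L)\big)\longrightarrow s\,Q(L\chi_1(L)), \]
where (\ref{second}) and (\ref{mean}) provide the domination. Thus $g\,\p_sF+c_1F^2$ is a constant multiple of $s$. The case $g=0$ identifies the constant, and we get
\[ g\,\p_sF=c_1\,(bs-F^2). \]
By (\ref{mean}), $F=\sqrt{bs}+3g/(20s)+o(g)$. Comparing the terms of first order in $g$ gives $c_1=-5/3$.

For fixed $g>0$, write $F=-(3g/5)\,u'/u$ with $u>0$. The equation becomes $(3g/5)^2u''=bs\,u$. Since $F>0$, the function $u$ is decreasing. It is therefore a multiple of $\Ai(b^{1/3}(3g/5)^{-2/3}s)$, which is the formula in the theorem.

Consider finally It\^o's measure on positive excursions, normalized so that the duration has density $(2\pi L^3)^{-1/2}$. The corresponding transform of duration and area is
\[ F_e(s,g)=-(2g)^{1/3}\,\frac{\Ai'}{\Ai}\big(2^{1/3}g^{-2/3}s\big), \]
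by the formula of Darling and Louchard (see \cite{Jan}). Hence
\[ F(s,g)=\sqrt{b/2}\;F_e\big(s,\tfrac35\sqrt{2/b}\;g\big), \]
and the first assertion follows from the uniqueness of Laplace transforms.
\endpf

\noindent{\bf Proof of Corollary \ref{bridge}.} A bridge of duration one whose boundary has length $L$ must be rescaled to duration $(l/L)^{3/2}$ in order to have length $l$. The change of variables from $t$ to $l$ turns $dt/t^2$ into $\frac32L^{3/2}\,l^{-5/2}\,dl$. This gives the first claim. The second follows from $\E[{\bf e}]=\sqrt{\pi/8}$, $\E[{\bf e}^2]=5/12$ and $\E[A]=\pi/5$.
\endpf

\noindent{\bf Remark.} The proof shows that the constant in Lemma \ref{reconnect} is $c_0=5/(6\pi)$. This allows a heuristic comparison with the lattice. For critical polygons the weight depends only on the number of steps, so the analogue of $c_0$ is one. Their scaling limit should therefore be $\frac5{6\pi}\mu$, and the constant $3/20$ in (\ref{mean}) should become $1/(8\pi)$. This agrees with the amplitude predicted by Cardy \cite{C1}, which reads $1/(4\pi)$ on the square lattice because only even perimeters occur there. To deduce the Airy law for lattice polygons from Theorem \ref{main}, one would need their convergence to $\mu$ at fixed perimeter.

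\end{document}
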